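\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hh}{\hat h}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{note}{Note}

\title{Integral points and Diophantine approximation on abelian varieties in positive characteristic}
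\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\subsubsection*{Abstract}
We settle Lang's conjecture on integral points for all abelian varieties over global function fields, and we prove the analogue of Faltings's approximation theorem with an optimal power saving. The proofs use $p$-descent and a finiteness theorem for iterated Frobenius traces.
\end{quotation}

\section*{Introduction}

This article carries two theorems of Faltings \cite{Fal} over to characteristic $p$. The first, conjectured by Lang, says that an affine open subset of an abelian variety has finitely many integral points. The second bounds the $v$-adic distance from a rational point to a subvariety. Voloch \cite{Vol95} took up both questions in positive characteristic and answered them for a class of ordinary abelian varieties. We treat every abelian variety, and we find the exact exponent in the approximation theorem.

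\bigskip

Let $K$ be the function field of a smooth projective curve $B$ with finite constant field $k$ of characteristic $p$, and let $A$ be an abelian variety over $K$. We write $\hh$ for the N\'eron--Tate height of a symmetric ample line bundle. For a place $v$ and a closed subscheme $X\subset A$, we write $\la_v(X,P)$ for the local height of $P$ with respect to $X$, which is minus the logarithm of the $v$-adic distance from $P$ to $X$ (see \cite{Sil}).

\begin{defi}
Let $U\subset A$ be an affine open subset and $S$ a finite set of places. A set $\Sigma\subset U(K)$ is $S$-integral if for every regular function $f$ on $U$ there is an $a\in K^\times$ with $af(\Sigma)\subset\mc O_S$.
\end{defi}

\begin{defi}
An abelian variety is isotrivial if it is isogenous over $\ov K$ to one defined over $\ov k$. We say that $A$ is traceless if $A_{\ov K}$ has no non-zero isotrivial abelian subvariety.
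\end{defi}

Over number fields, the situation is as follows.

\begin{thm}[{Faltings, 1991 \cite{Fal}}]
Let $A$ be an abelian variety over a number field. Every $S$-integral subset of an affine open subset of $A$ is finite. For given $X$, $v$ and $\epsilon>0$, one has $\la_v(X,P)\leq\epsilon\hh(P)+O(1)$ for all rational points $P\notin X$.
\end{thm}

\begin{note}
For function fields of characteristic $0$, see Buium--Voloch \cite{BV93} and the recent work of Gao \cite{Gao}. In characteristic $p$, elliptic curves were treated in \cite{Vol90}. The results of \cite{Vol95} concern ordinary traceless varieties with finitely many $p$-primary torsion points over $K^{\mathrm{sep}}$. Hrushovski \cite[\S6]{Hru} reduced the approximation problem for traceless varieties to the case where $X$ is a translate of an abelian subvariety. As far as we know, both questions have remained open beyond this.
\end{note}

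Frobenius orbits contradict both statements when $A$ has an isotrivial factor. Our first result shows that they account for all failures of finiteness. Choose an abelian variety $G$ over a finite field and a homomorphism $\iota:G_{\ov K}\to A_{\ov K}$ with finite kernel, whose image is the largest isotrivial abelian subvariety. Let $\Fr$ be the Frobenius endomorphism of $G$, and put $d=\dim G$.

\begin{thm}\label{int}
Let $A$ be any abelian variety over $K$, let $U\subset A$ be an affine open subset, and let $\Sigma\subset U(K)$ be $S$-integral.

$i)$ The set $\Sigma$ is contained in a finite union of sets of the form
\[\left\{Q_0+\iota(\Fr^{n_1}Q_1+\dots+\Fr^{n_d}Q_d)\ \vert\ n_1,\dots,n_d\geq0\right\},\]
with $Q_0\in A(\ov K)$ and $Q_1,\dots,Q_d\in G(\ov K)$. In particular, $\Sigma$ is finite if $A$ is traceless.

$ii)$ If $Z$ is an irreducible component of the Zariski closure of $\Sigma$, then $Z\cap U$ is a translate of $\iota(U_0)$, for some locally closed subvariety $U_0\subset G$ defined over $\ov k$.
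\end{thm}

The sets in $i)$ are of the kind that Moosa and Scanlon \cite{MS} met in the isotrivial Mordell--Lang problem.

To state the second result, suppose first that $A_{\ov K}$ is simple, and let $E$ be the centre of $\End(A_{\ov K})\otimes\Q$. Up to isogeny, $A_{\ov K}[p^\infty]$ is a product of factors indexed by the places $\mf p\mid p$ of $E$. Let $\mu_{\mf p}$ be the largest slope of the $\mf p$-th factor, multiplicative groups having slope $1$. We define $\theta(A)$ by
\[\frac1{\theta(A)}=2\sum_{\mf p\mid p}\frac{[E_{\mf p}:\Q_p]}{[E:\Q]}\,\mu_{\mf p}.\]
In general, $\theta(A)$ is the maximum of $\theta$ over the simple factors of $A_{\ov K}$.

\begin{thm}\label{approx}
Let $A\neq0$ be traceless. Then $\frac12\leq\theta(A)<1$, and for every closed subscheme $X\subset A$ and every place $v$ there is a constant $c$ such that
\[\la_v(X,P)\leq c\,\bigl(1+\hh(P)\bigr)^{\theta(A)}\qquad\text{for all }P\in A(K)\setminus X.\]
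After a suitable finite extension of $K$, this fails for every smaller exponent, at every place, already for $X=\{0\}$.
\end{thm}

For example, if $\End(A_{\ov K})=\Z$, the exponent is $1/2$ when $A$ has positive $p$-rank, and it is $3/4$ when $A$ has slopes $1/3$ and $2/3$.

\bigskip

In Section 1 we attach to $A$ a sequence of isogenous varieties $A_n$, its iterated Frobenius traces. They are images of multiplication by $p$ on jet schemes, a construction used for the Mordell--Lang problem by Buium--Voloch \cite{BV96}, R\"ossler \cite{Ros13} and Corpet \cite{Cor}. A point which is $v$-adically very close to $0$ comes from some $A_n$ with $n$ large. The main new step is that the $A_n$ have bounded height, and hence fall into finitely many isomorphism classes. Heights along other chains of $p$-isogenies were bounded, to similar effect, by R\"ossler \cite{Ros20} and Yuan \cite{Yuan}.

Section 2 deduces Theorem \ref{approx}. The decomposition of $A[p^\infty]$ under endomorphisms also governs the results of D'Addezio \cite{DAd} and Ambrosi \cite{Amb} on separable torsion and perfect points, but we do not use those results. Theorem \ref{int} is proved in Section 3, where $p$-descent plays the part of the logarithmic derivative in \cite{BV93}.

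\section{Frobenius traces}

In this section we construct the varieties $A_n$ and prove that there are only finitely many of them. We begin with some conventions.

\subsection{Twists and local heights}

Let $q=p^n$. For a scheme, sheaf or section $Y$ over $K$, we write $Y^{(q)}$ for its base change along $x\mapsto x^q$, and we call such an object a twist. The relative Frobenius is $F^n:A\to A^{(q)}$ and the Verschiebung is $V^n:A^{(q)}\to A$, so that $V^nF^n=[q]$.

Fix $t\in K\setminus K^p$. Then $1,t,\dots,t^{q-1}$ is a basis of $K$ over $K^q$, and of $K_v$ over $K_v^q$ for every $v$. So a section $s$ of a twisted line bundle is uniquely a sum $\sum_{i<q}t^is_i^{(q)}$, and $s(F^nQ)=\sum t^is_i(Q)^q$. Since all norms on $K_v$ over $K_v^q$ are equivalent, we have
\begin{equation}\label{norm}
v\Bigl(\sum_{i<q}t^iy_i^q\Bigr)=q\min_iv(y_i)+O(1)
\end{equation}
for $y_i\in K_v$ not all zero, with an error depending only on $t$, $q$ and $v$.

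We use the standard properties of local heights \cite{Sil}. Up to bounded functions, they are compatible with inverse images and increase with $X$. If $X$ is contained in $\bigcup X_j$ as a set, then $\la_v(X,\cdot)\ll1+\sum\la_v(X_j,\cdot)$. For $X=\{0\}$ we make the intrinsic choice
\[\la_v(P)=\sup\{j\geq0\ \vert\ P\text{ reduces to $0$ modulo $\mf m_v^j$ on the N\'eron model}\}.\]

\begin{lem}\label{flat}
Let $W\subset A^{(q)}$ be a closed subscheme. There is a closed subscheme $W^\flat\subset A$ such that $(W^\flat)^{(q)}\subset W$ and
\[\la_v(W,F^nQ)=q\,\la_v(W^\flat,Q)+O(1)\qquad\text{for }Q\in A(K).\]
\end{lem}

\begin{proof}
Embed $A$ in a projective space. Write each member of a finite set of homogeneous equations of $W$ as $\sum t^is_i^{(q)}$, and let $W^\flat$ be cut out by all the $s_i$. The formula follows from \eqref{norm}.
\end{proof}

\subsection{Construction of the traces}

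Let $R$ be the Weil restriction of $A$ along the Frobenius of $K$, so that $R(T)=A(T^{(p)})$ for every $K$-scheme $T$. It is a smooth connected commutative group, and $R(K)=A(K)$. Over $\ov K$ it is the scheme of $(p-1)$-jets of $A^{(1/p)}$. It is therefore an extension of $A^{(1/p)}$ by a group killed by $p$.

It follows that $A_1:=pR$ is an abelian subvariety of $R$ of dimension $\dim A$. Every homomorphism from an abelian variety $C$ to $R$ lands in $A_1$, because $C=pC$. Thus
\[\Hom(C,A_1)=\Hom(C^{(p)},A),\]
which says that $A_1$ is a Chow trace for the extension $K/K^p$. Let $\tau:A_1^{(p)}\to A$ be the universal homomorphism. The Verschiebung factors through $\tau$, so $\tau$ is an isogeny of $p$-power degree. We put $\phi=\tau\circ F:A_1\to A$. On $K$-points, $\phi$ is the inclusion $A_1(K)\subset R(K)=A(K)$.

\begin{lem}\label{local}
$i)$ If $\xi\in\Lie A_1$ is non-zero, then $d\tau(\xi^{(p)})\neq0$.

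$ii)$ For each place $v$ there is a constant $c>0$ such that every non-zero $P\in A(K)$ with $\la_v(P)>c$ can be written $P=\phi(Q)$, with $Q\in A_1(K)$ and $\la_v(Q)\geq(\la_v(P)-c)/p$.
\end{lem}

\begin{proof}
The map $\xi\mapsto d\tau(\xi^{(p)})$ is the differential of the closed immersion $A_1\to R$. This gives $i)$.

The identification $R(K_v)=A(K_v)$ is a homeomorphism, so $A_1(K_v)$ is a closed subgroup of $A(K_v)$. It meets $A(K)$ in $A_1(K)$, which contains $pA(K)$ and hence has finite index. The other cosets of $A_1(K)$ therefore stay away from $0$. So $P=\phi(Q)$ as soon as $\la_v(P)$ is large.

Now apply Lemma \ref{flat} to $W=\ker\tau$. The inclusion $W^\flat\to R$ corresponds to the zero morphism $(W^\flat)^{(p)}\to A$, so $W^\flat$ is contained in the reduced point $0$. Hence $\la_v(\phi(Q))\leq p\la_v(Q)+O(1)$.
\end{proof}

\begin{defi}
The Frobenius traces of $A$ are $A_0=A$ and $A_{n+1}=(A_n)_1$. By composition we get isogenies $\tau_n:A_n^{(p^n)}\to A$ and $\phi_n=\tau_n\circ F^n:A_n\to A$. Every homomorphism $C^{(p^n)}\to A$ from the twist of an abelian variety factors through $\tau_n$.
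\end{defi}

\subsection{A finiteness theorem}

Fix a prime $\ell\geq3$ different from $p$. We say that an abelian variety $C$ has level $\ell$ if all points of $(C\times C^\vee)[\ell]$ are rational over $K$. This holds after a finite extension. It is preserved by duals, twists and isogenies of $p$-power degree, and it implies semi-stable reduction.

For such a $C$, let $\mf g_C$ be the Lie algebra of the N\'eron model, a vector bundle on $B$. Let $\omega_C$ be its dual, and put $h(C)=\deg\omega_C$. Homomorphisms induce maps of these bundles, and $\mf g_{C^{(p)}}$ is the Frobenius pull-back of $\mf g_C$. In particular $h(C^{(p)})=p\,h(C)$. We need three known facts.

\begin{itemize}
\item[(a)] The variety $\tilde C=(C\times C^\vee)^4$ has a principal polarization, so it defines a $K$-point of the fine moduli scheme of level $\ell$. In a given dimension, only finitely many $C$ have $h(C)$ below a given bound, and $h(C)=0$ only if $C$ is isotrivial (Zarhin and Moret-Bailly, see \cite[Chap. IX--XII]{MB}).
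\item[(b)] The Hodge sequence of $H^1_{dR}(\tilde C/K)$ extends to an exact sequence of vector bundles $0\to\omega_{\tilde C}\to\mc H\to\mf g_{\tilde C^\vee}\to0$ on $B$. On $\mc H$, the Gauss--Manin connection $\nabla$ has at worst logarithmic poles, at the places of bad reduction \cite[Chap. VI, \S\S1 and 4]{FC}.
\item[(c)] Let $H\subset C$ be a subgroup scheme of height one, and let $\mf h\subset\mf g_C$ be the subbundle with generic fiber $\Lie H$. Then $h(C/H)=h(C)-(p-1)\deg\mf h$. This comes from the exact sequence $0\to\mf h\to\mf g_C\to\mf g_{C/H}\to F_B^*\mf h\to0$ (see \cite{Yuan} or \cite[\S4]{GLP}).
\end{itemize}

We first compute the trace from the Gauss--Manin connection. Let $C$ have level $\ell$ and dimension $g$. Write $\Omega_C\subset H^1_{dR}(C/K)$ for the space of invariant differentials, and $\pi$ for the projection onto $H^1(C,\mc O_C)=\Lie C^\vee$. Let $W$ be the smallest $\nabla$-stable subspace containing $\Omega_C$. Let $\mf h\subset\Lie C^\vee$ be the smallest subspace which contains $\pi(W)$ and is stable under $x\mapsto x^{[p]}$. It is the Lie algebra of a subgroup scheme $H\subset C^\vee$ of height one.

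\begin{prop}\label{GM}
We have $(C_1^\vee)^{(p)}\simeq C^\vee/H$.
\end{prop}

\begin{proof}
Let $f:C'\to C$ be the isogeny dual to $C^\vee\to C^\vee/H$. The kernel of $f^*$ on $H^1(C,\mc O_C)$ is $\mf h$, and $\deg f=p^{\dim\mf h}$.

The invariant differentials of a twist form a $\nabla$-stable subspace. So $\tau^*$ maps $W$ into $\Omega_{C_1^{(p)}}$, and the differential of $\tau^\vee$ kills $\mf h$. Thus $\tau^\vee$ kills $H$, and $\tau$ factors through $f$. It remains to show that $C'$ is a twist. Indeed $f$ will then factor through $\tau$, and comparing degrees gives $C'\simeq C_1^{(p)}$.

Put $W'=\pi^{-1}(\mf h)$, a space of dimension $g+\dim\mf h$. The absolute Frobenius acts on $H^1_{dR}(C/K)$ by a $p$-linear map whose values are killed by $\nabla$. On $H^1(C,\mc O_C)$ it induces $x\mapsto x^{[p]}$ \cite[\S15]{Mum}. So $W'$ is spanned by $W$ and by vectors killed by $\nabla$, and it is therefore $\nabla$-stable.

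We have $f^*W'\subset\Omega_{C'}$. Over $\ov K$, the map $f^*$ on $H^1_{dR}$ is the reduction modulo $p$ of a map of Dieudonn\'e modules whose cokernel has length $\dim\mf h$. So its kernel has dimension at most $\dim\mf h$. This forces $f^*W'=\Omega_{C'}$, and $\Omega_{C'}$ is $\nabla$-stable.

The Kodaira--Spencer class of $C'$ is thus zero, and by duality so is that of $\tilde C'$. The moduli point of $\tilde C'$ then has zero differential, so it is defined over $K^p$. Hence $\tilde C'$ is a twist. By Chow's rigidity theorem \cite[Theorem 3.19]{Con}, the projector onto the factor $C'$ is a twist too, and so is $C'$.
\end{proof}

\begin{thm}\label{finite}
If $A$ has level $\ell$, its Frobenius traces fall into finitely many isomorphism classes.
\end{thm}

\begin{proof}
Let $\nu(C)$ be the largest degree of a line subbundle of $\mf g_C$. If $\mc L\subset\mf g_{C_1}$ is a line subbundle, then $d\tau$ gives a map $\mc L^p\to\mf g_C$, which is non-zero by Lemma \ref{local}. So $\nu(C_1)\leq\nu(C)/p$, and the numbers $\nu(A_n)$ are bounded above.

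Fix a non-zero derivation $\partial$ of $K$. Choose a divisor $\Delta>0$ on $B$, containing the places of bad reduction of $A$, such that $\partial$ is a section of $T_B(\Delta-\Delta_{\mathrm{red}})$. Fix also a closed point $b\in B$. By Serre duality and the bound on $\nu$, there is an $m\geq0$ such that $H^1(B,\omega_{A_n}(m\Delta-b))=0$ for all $n$. The global sections of $\omega_{A_n}(m\Delta)$ then span the fiber at $b$, so they span $\Omega_{A_n}$ over $K$.

Let $C=A_n$ and $g=\dim A$. The subspace $\mf h$ of Proposition \ref{GM} is spanned by the vectors
\[\pi(\nabla_\partial^i\eta)^{[p^j]},\qquad\eta\in H^0(B,\omega_C(m\Delta)),\quad0\leq i,j\leq g.\]
In (b), the operator $\nabla_\partial$ maps $\mc H(r\Delta)$ into $\mc H((r+1)\Delta)$. Since $C$ is a direct factor of $\tilde C$, the vectors above are global sections of $\mf g_{C^\vee}(N\Delta)$, where $N=p^g(m+g)$. So the subbundle of $\mf g_{C^\vee}$ defined by $\mf h$ has degree at least $-gN\deg\Delta$. Proposition \ref{GM} and (c) now give
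\[p\,h(A_{n+1}^\vee)\leq h(A_n^\vee)+(p-1)\,gN\deg\Delta.\]
As $N$ does not depend on $n$, the heights $h(A_n^\vee)$ are bounded, and we conclude by (a).
\end{proof}

\begin{cor}\label{growth}
If $A$ has level $\ell$ and is not isotrivial, there is a $\delta>0$ such that $\deg\tau_n\gg p^{\delta n}$.
\end{cor}

\begin{proof}
By the theorem, $A_{m+r}\simeq A_m$ for some $m\geq0$ and $r\geq1$. From the index $m$ on, the degrees of the isogenies $A_{n+1}^{(p)}\to A_n$ are then periodic. If they were all equal to $1$, we would have $A_m^{(p^r)}\simeq A_m$. This would give $h(A_m)=0$, and $A$ would be isotrivial.
\end{proof}

\section{The approximation theorem}

We first treat the distance to the origin in a simple abelian variety, and then reduce Theorem \ref{approx} to that case.

\subsection{Distance to the origin}

In this subsection $A$ is geometrically simple, non-isotrivial and of level $\ell$. We assume that $\Lambda=\End_K(A)$ is a maximal order in $\End(A_{\ov K})\otimes\Q$. Put $\theta=\theta(A)$, $g=\dim A$ and $\rho=\operatorname{rank}\Lambda$, and fix a norm on $\Lambda\otimes\mathbb R$.

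Let $I_n\subset\Lambda$ be the set of endomorphisms which kill $\ker F^n$. It contains $p^n$. It is a two-sided ideal, because $\ker F^n$ is stable under $\Lambda$.

\begin{lem}\label{min}
The smallest norm of a non-zero element of $I_n$ is $\asymp p^{n/2\theta}$.
\end{lem}

\begin{proof}
We have $\Lambda\otimes\Z_p=\prod\Lambda_{\mf p}$, and $A[p^\infty]$ decomposes accordingly. Let $j_{\mf p}$ be the least $j\geq0$ such that $p^j$ kills the kernel of $F^n$ on the $\mf p$-th factor. By the Dieudonn\'e--Manin classification, $j_{\mf p}=n\mu_{\mf p}+O(1)$.

The two-sided ideals of $\Lambda_{\mf p}$ form a chain. So the $\mf p$-part of $I_n$ lies between $p^{j_{\mf p}}\Lambda_{\mf p}$ and $p^{j_{\mf p}-1}\Lambda_{\mf p}$. The rank of $\Lambda_{\mf p}$ is $\rho[E_{\mf p}:\Q_p]/[E:\Q]$, and therefore
\[[\Lambda:I_n]\asymp p^{n\rho/2\theta}.\]
Minkowski's theorem gives the upper bound. Conversely, if $0\neq\alpha\in I_n$, then $\|\alpha\|^\rho\gg[\Lambda:\Lambda\alpha]\geq[\Lambda:I_n]$.
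\end{proof}

\begin{prop}\label{origin}
Let $v$ be a place of $K$.

$i)$ We have $\frac12\leq\theta<1$.

$ii)$ We have $\la_v(P)\ll(1+\hh(P))^\theta$ for all non-zero $P\in A(K)$.

$iii)$ If $A(K)$ is infinite, it contains infinitely many $P$ with $\la_v(P)\gg\hh(P)^\theta$.
\end{prop}

\begin{proof}
Let $\alpha_n$ be a non-zero element of $I_n$ of smallest norm.

$i)$ The lower bound holds because $\mu_{\mf p}\leq1$. We can write $\alpha_n=\beta\circ F^n$, and $\beta$ factors through $\tau_n$. Hence
\[p^{ng}\deg\tau_n\leq\deg\alpha_n\ll\|\alpha_n\|^{2g}\ll p^{ng/\theta}.\]
Corollary \ref{growth} then gives $\theta<1$.

$ii)$ By Theorem \ref{finite}, one constant $c$ serves in Lemma \ref{local} for all the $A_n$. For the same reason there is an integer $N>0$, independent of $n$, and there are isogenies $w_n:A\to A_n$ and $w_n':A_n\to A$ with $w_nw_n'=[N]$.

Since $A(K)$ has finite torsion, we may assume that $P$ has infinite order. Suppose that $\la_v(P)>2cp^n$. Applying Lemma \ref{local} repeatedly, we find $P_j\in A_j(K)$ for $j\leq n$, with
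\[P=\phi_j(P_j)\quad\text{and}\quad\la_v(P_j)\geq p^{-j}\la_v(P)-c>c.\]
Thus $NP=\alpha Q$, where $\alpha=\phi_nw_n$ and $Q=w_n'P_n$. We have $\alpha\in I_n$, since $\alpha=\tau_nw_n^{(p^n)}F^n$.

The quotient of $A(K)$ by its torsion is a finitely generated torsion-free $\Lambda$-module. Fix an embedding of it in some $\Lambda^s$. Then $\hh$ is comparable to the square of the norm. The image of $NP$ is a non-zero vector with coordinates in $I_n$, so $\hh(P)\gg p^{n/\theta}$ by Lemma \ref{min}. Taking $n$ as large as possible proves $ii)$.

$iii)$ The formal group of the N\'eron model at $v$ defines a subgroup of finite index in $A(K_v)$. So it contains a point $Q\in A(K)$ of infinite order. On this formal group, $\alpha_n$ is given by power series over $\mc O_v$ without constant term. They involve only the $p^n$-th powers of the coordinates, because $\alpha_n$ kills $\ker F^n$. Hence $\la_v(\alpha_nQ)\geq p^n$, while $0<\hh(\alpha_nQ)\ll\|\alpha_n\|^2\ll p^{n/\theta}$.
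\end{proof}

\subsection{Distance to a subvariety}

The reduction to translates of abelian subvarieties is due to Hrushovski \cite[\S6]{Hru}. We derive what we need from the sparsity theorem for $p$-divisible liftings of R\"ossler \cite[\S4]{Ros13} (see also Corpet \cite[Corollary 3.3]{Cor}). Combined with the Manin--Mumford theorem \cite{PR,Sca}, it gives the following statement.

\begin{thm}[R\"ossler]\label{sparse}
Let $A$ be traceless, and let $X\subset A$ be a geometrically integral subvariety which is not a translate of an abelian subvariety over $\ov K$. Let $w$ be a place of good reduction with uniformizer $u$. Let $\mc X\subset\mc A$ be the closure of $X$ in the abelian scheme over $\mc O_w$, and suppose that its special fiber is geometrically integral. Put $R_m=\ov k[[u]]/(u^{m+1})$.

Then there is an $m$ such that, for every $\ga\in A(K)$, some point of $(\mc X-\ga)(\ov k)$ has no lifting to $(\mc X-\ga)(R_m)\cap p^m\mc A(R_m)$.
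\end{thm}

\begin{lem}\label{drop}
For $X$ as in Theorem \ref{sparse}, there is a closed subset $X'\subsetneq X$ such that $\la_v(X,P)\ll1+\la_v(X',P)$ for $P\in A(K)$.
\end{lem}

\begin{proof}
Choose $w$ and $m$ as in the theorem, and put $q=p^m$. For $\ga\in A(K)$, let $W\subset A^{(q)}$ be the inverse image of $X-\ga$ under $V^m$. Put $Y=W^\flat$, and let $X_\ga=\ga+[q](Y)$, a closed subset of $X$. By Lemma \ref{flat}, for $P=\ga+qQ$ we have
\[\la_v(X,P)=q\,\la_v(Y,Q)+O(1)\ll1+\la_v(X_\ga,P).\]
Since $A(K)/qA(K)$ is finite, it is enough to show that $X_\ga\neq X$.

Suppose that $X_\ga=X$, and let $\mc Y\subset\mc A$ be the schematic closure of $Y$. Every $x\in(\mc X-\ga)(\ov k)$ is then of the form $qy$ with $y\in\mc Y(\ov k)$. Lift $y$ to a point $\tilde y\in\mc A(R_m)$. We have $u^q=0$ in $R_m$, so $f(\tilde y)^q=0$ for every local equation $f$ of $\mc Y$. This means that $F^m\tilde y\in\mc Y^{(q)}(R_m)$. By flatness, $V^m$ maps $\mc Y^{(q)}$ into $\mc X-\ga$. So $q\tilde y$ is a lifting of $x$ in $(\mc X-\ga)(R_m)$, contrary to Theorem \ref{sparse}.
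\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
For the upper bound we may replace $K$ by any finite extension. We can then choose an isogeny from $A$ to a product of varieties satisfying the assumptions of Proposition \ref{origin}. A point $P$ of infinite order has a component $P'$ of infinite order, and we have $\la_v(P)\leq\la_v(P')$ and $\hh(P')\ll\hh(P)$. This proves the inequality for $X=\{0\}$, along with the bounds on $\theta(A)$.

For general $X$ we use induction on the dimension. After extending $K$, we may assume that $X$ is geometrically integral. If $X$ is a translate of an abelian subvariety $C\neq A$, we apply the case just treated to $A/C$, which is traceless and satisfies $\theta(A/C)\leq\theta(A)$. Otherwise Lemma \ref{drop} lowers the dimension.

Finally, over a suitable finite extension, there is a homomorphism $C\to A$ with finite kernel, where $C$ is as in Proposition \ref{origin}, $\theta(C)=\theta(A)$ and $C(K)$ is infinite. The images of the points given by part $iii)$ show that the exponent cannot be lowered.
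\end{proof}

\section{Integral points}

We now prove Theorem \ref{int}. The complement of $U$ is the support of an ample divisor \cite[\S6]{Mum}, and we let $D$ be twice that divisor. We write $t_\ga$ for the translation by $\ga$.

Integrality is preserved by finite extensions of $K$. It is also preserved by inverse images under finite morphisms, since regular functions upstairs are integral over those downstairs. To prove the theorem we may split $\Sigma$ into finitely many pieces, and so assume that its Zariski closure $Z$ is irreducible.

\subsection{Descent of the boundary}

\begin{lem}\label{bundle}
For every line bundle $L$ on $A$ and every $q=p^n$, the bundle $(V^n)^*L^2$ is a twist.
\end{lem}

\begin{proof}
Write $L^2=L_+\otimes L_-$, with $L_\pm=L\otimes[-1]^*L^{\pm1}$. Recall that the dual of $V^n$ is $F^n$. The bundle $L_-$ is a point $x\in A^\vee(K)$, and its pull-back is $F^nx=x^{(q)}$.

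We have $L_+\simeq(1,\varphi_L)^*\mc P$, where $\mc P$ is the Poincar\'e bundle and $\varphi_L:A\to A^\vee$ is the homomorphism attached to $L$. Since $F^n\varphi_LV^n=q\,\varphi_L^{(q)}$, the pull-back of $L_+$ is the twist of $L_+^q$.
\end{proof}

\begin{prop}\label{descent}
Let $q=p^n$. There are a point $\ga\in\Sigma$, a geometrically integral subvariety $Y\subset A$ and an effective Cartier divisor $D_Y$ on $Y$ such that:
\begin{itemize}
\item $\ga+[q](Y)=Z$, and the set $T=\{Q\in Y(K)\ \vert\ \ga+qQ\in\Sigma\}$ is dense in $Y$;
\item the inverse image of $D$ under $t_\ga\circ V^n:Y^{(q)}\to Z$ is the twist $D_Y^{(q)}$.
\end{itemize}
\end{prop}

\begin{proof}
As $A(K)/qA(K)$ is finite, there is a $\ga\in\Sigma$ such that $\Sigma\cap(\ga+qA(K))$ is dense in $Z$. Take for $Y$ an irreducible component of the closure of $\{Q\in A(K)\ \vert\ \ga+qQ\in\Sigma\}$ which maps onto $Z$. Its rational points are dense, so it is geometrically integral.

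By Lemma \ref{bundle}, the divisor $(t_\ga V^n)^*D$ on $A^{(q)}$ is defined by a section $s$ of a twisted line bundle. Write $s=\sum t^is_i^{(q)}$, and put $f_i=s_i^{(q)}/s$. These functions are regular on $(t_\ga V^n)^{-1}(U)$, where the points $F^nQ$ with $Q\in T$ form an $S$-integral set. So the values $f_i(F^nQ)$ have bounded denominators outside $S$. On the other hand, after trivializing the fiber at $Q$, we have
\[f_i(F^nQ)=\frac{y_i^q}{\sum_jt^jy_j^q},\qquad y_j=s_j(Q)\in K.\]
By \eqref{norm}, their valuations at the places of $S$ are bounded below.

All these values thus lie in $H^0(B,\mc O_B(\Delta))$ for some divisor $\Delta$, and this is a finite set. Since $F^nT$ is dense in $Y^{(q)}$, each $f_i$ is constant on $Y^{(q)}$. One of the constants is non-zero, because $\sum t^if_i=1$. For this $i$, we take for $D_Y$ the divisor of $s_i$ on $Y$.
\end{proof}

\subsection{Reduction to a constant abelian variety}

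After a finite extension of $K$, there is an isogeny $G_K\times A'\to A$ extending $\iota$, with $G$ defined over $k$ and $A'$ traceless. The inverse image of $A(K)$ is a finitely generated group, so it becomes rational after a further extension. We may therefore assume that $A=G_K\times A'$. We use the Mordell--Lang theorem in the following form.

\begin{thm}[{Hrushovski, 1996 \cite{Hru}}]\label{ML}
Let $Z\subset A$ be an irreducible subvariety in which $Z(K)$ is dense. Let $H$ be the largest abelian subvariety of $A_{\ov K}$ with $Z+H=Z$. Then $Z/H$ is contained in a translate of an isotrivial abelian subvariety of $A_{\ov K}/H$.
\end{thm}

\begin{prop}\label{fiber}
The image of $Z$ in $A'$ is a point.
\end{prop}

\begin{proof}
As $G$ and $A'$ have no isogeny factor in common, $H$ is the product of abelian subvarieties of $G$ and of $A'$. Let $C\subset A'$ be the second one. By Theorem \ref{ML}, the image of $Z$ in the traceless variety $A'/C$ is a point. So we must show that $C=0$.

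Suppose that $C\neq0$, and extend $K$ so that $C$ is defined over $K$ and has level $\ell$. Let $\varphi$ be the polarization of $C$ induced by $D$, and let $N>0$ be an integer which kills $\ker\varphi$.

Apply Proposition \ref{descent} with any $q=p^n$. The variety $Y$ is an irreducible component of $[q]^{-1}(Z-\ga)$, so it is stable under $C$. Pick $Q\in T$ and put $P=\ga+qQ$. Let $D'$ be the pull-back of $D$ to $C$ under $x\mapsto P+x$, and let $D''$ be the pull-back of $D_Y$ under $x\mapsto Q+x$. These are effective divisors on $C$, and
\[(V^n)^*D'=D''^{(q)}.\]
Consider the scheme-theoretic stabilizers of both sides. Since $V^n$ is faithfully flat, we get $(V^n)^{-1}\Stab(D')=\Stab(D'')^{(q)}$, and hence
\[C/\Stab(D')\simeq\bigl(C/\Stab(D'')\bigr)^{(q)}.\]
Now $\Stab(D')\subset\ker\varphi$. So $[N]$ factors through an isogeny from this twist to $C$, of degree at most $N^{2\dim C}$. That isogeny factors through $\tau_n:C_n^{(q)}\to C$. Thus $\deg\tau_n$ is bounded independently of $n$, which contradicts Corollary \ref{growth}.
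\end{proof}

\subsection{The constant case}

By Proposition \ref{fiber}, we may restrict to a fiber of $A\to A'$ and assume that $A=G_K$. Fix a place $v$, and let $k_v\subset K_v$ be its field of constants.

\begin{prop}\label{center}
Suppose that $\dim Z>0$. The $v$-adic closure of $\Sigma$ contains a point $c$ such that the sets $Z-c$ and $(Z\setminus U)-c$ are defined over $\ov k$. This point is algebraic over $K$. If $Z$ and $Z\setminus U$ are themselves defined over $\ov k$, then $c\in G(k_v)$.
\end{prop}

\begin{proof}
Let $q=p^n$ run through the powers of $\#k$. Then $A^{(q)}=A$, twisted subschemes are defined over $K^q$, and $V^n$ is defined over $k$. Let $\ga_q$, $Y$ and $D_Y$ be given by Proposition \ref{descent}. Then $Z-\ga_q=V^n(Y^{(q)})$ is defined over $K^q$.

The schematic image of $D_Y^{(q)}$ under $V^n$ is also defined over $K^q$. It is a closed subscheme of $(Z\cap D)-\ga_q$ with the same support. Its geometric cycle is therefore the translate by $-\ga_q$ of a cycle $\xi\leq[Z\cap D]$ whose support is $Z\setminus U$. There are only finitely many such cycles, and $A(K_v)$ is compact. So along a subsequence, $\xi$ is fixed and $\ga_q$ tends to some $c\in A(K_v)$.

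Embed $G$ in a projective space over $k$. The Chow points of $Z-\ga_q$ and $\xi-\ga_q$ have coordinates in $K^q$, and they depend continuously on the translation (see \cite[Chap. 5, \S4]{GIT}). The subfields $K_v^q$ are closed and decreasing, with intersection $k_v$. So the Chow points of $Z-c$ and $\xi-c$ are defined over $k_v$. This proves the first assertion.

Consider now the set of all $a$ such that $Z-a=Z-c$ and $(Z\setminus U)-a=(Z\setminus U)-c$. It is closed and defined over $\ov K$, and it is defined over $\ov k$ if $Z$ and $Z\setminus U$ are. It is a coset of the stabilizer of the pair $(Z,Z\setminus U)$. That stabilizer is finite, since its orbits in the affine variety $Z\cap U$ are complete. The remaining assertions follow.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{int}]
Part $ii)$ follows from Propositions \ref{fiber} and \ref{center}. For part $i)$, we show by induction on $r=\dim Z$ that $\Sigma$ lies in finitely many sets of the stated form with $r$ Frobenius terms. This is clear for $r=0$. Enlarging $k$ replaces $\Fr$ by a power, which does no harm.

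Let $r>0$. After extending $K$ and translating by the point $c$ of Proposition \ref{center}, we may assume that $U_0=Z\cap U$ is an affine variety over $k$. After enlarging $S$, we have $\Sigma\subset U_0(\mc O_S)$. Put $q_0=\#k$, so that $\Fr$ raises coordinates to the power $q_0$, and let
\[\Pi=U_0(\mc O_S)\setminus G(K^{q_0}).\]
This is an $S$-integral subset of $U$, and
\begin{equation}\label{orbit}
U_0(\mc O_S)=U_0(k)\cup\bigcup_{n\geq0}\Fr^n\Pi.
\end{equation}

We claim that $\Pi$ is not dense in $Z$. The subgroup $G(K^{q_0})=\Fr G(K)$ contains $q_0G(K)$, so it has finite index in $G(K)$. It is the intersection of $G(K)$ with the closed subgroup $G(K_v^{q_0})$ of $G(K_v)$. Hence $\Pi$ lies in finitely many non-trivial cosets of $G(K_v^{q_0})$, and its $v$-adic closure does not meet $G(k_v)$. If $\Pi$ were dense in $Z$, this would contradict Proposition \ref{center} applied to $\Pi$.

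The induction hypothesis therefore applies to the components of the closure of $\Pi$. So $\Pi$ is covered by finitely many sets $\{Q_0+\sum_{i=1}^{r-1}\Fr^{n_i}Q_i\}$. The images of such a set under the powers of $\Fr$ lie in $\{\sum_{i=0}^{r-1}\Fr^{n_i}Q_i\}$, which has $r$ Frobenius terms. By \eqref{orbit}, this completes the induction.
\end{proof}

\begin{rem}
The number of terms in Theorem \ref{int} cannot be reduced. Let $C$ be an elliptic curve over $k$, and let $Q\in C(K)$ be non-constant. The points $(\Fr^{n_1}Q,\dots,\Fr^{n_d}Q)$ form a Zariski dense subset of $(C\setminus\{0\})^d$, which is $S$-integral for a suitable $S$. A set with fewer than $d$ Frobenius terms lies in a translate of a sum of fewer than $d$ curves, so finitely many such sets cannot cover these points.
\end{rem}

\end{document}
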